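\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbb #1}}
\newcommand\tint{{\textstyle\int}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Adl}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Bi-Hamiltonian deformations of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
The deformations of a semisimple pair of compatible Hamiltonian operators of hydrodynamic type are classified by their central invariants. In general they are infinite series. We ask when such a series is Miura equivalent to a pair of differential operators. Assuming that the central invariants are nonzero, we show that the symbol of such a pair defines a crystallographic root system, whose root lengths determine the central invariants. We then solve the problem for all indecomposable semisimple Frobenius manifolds. The answer consists of three series of rational superpotentials, the five exceptional Weyl groups, and their inversions. In particular, we determine which of the corresponding Dubrovin--Zhang hierarchies have a bi-Hamiltonian structure of finite order.
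\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Two Hamiltonian operators $H$ and $K$ in $\ell$ dependent variables are \emph{compatible} if every member of the pencil $K_z=H-zK$ is Hamiltonian. De Sole and Kac \cite{DSK12} proved that the essential variational Poisson cohomology of a quasiconstant operator $K$ with invertible leading coefficient vanishes. They pointed to the classification of compatible pairs and to the theory of their deformations as uses of this result. The present paper is about the place where these two problems meet.

The deformation theory in question is that of Dubrovin and Zhang \cite{DZ01}. Give degree $n$ to $\partial^n$ and to $u^{(n)}$. One considers pencils
\begin{equation}\label{eq:pencil}
K_z=K_z^{[1]}+K_z^{[2]}+K_z^{[3]}+\cdots\,,\qquad \deg K_z^{[n]}=n\,,
\end{equation}
in which the coefficient of $\partial$ in $K_z^{[1]}$ is a metric of the form
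\begin{equation}\label{eq:metric}
g_z^{ij}=f^i(u)\,(u^i-z)\,\delta^{ij}\,.
\end{equation}
The formal classification of these pencils is complete. For a given leading term, their classes under Miura transformations correspond bijectively to $\ell$-tuples of functions $c_1(u^1),\dots,c_\ell(u^\ell)$, the \emph{central invariants} \cite{LZ05,DLZ06,CPS18}. Every semisimple Frobenius manifold provides a leading term. The choice $c_i=\frac1{24}$ then gives the bi-Hamiltonian structure of its Dubrovin--Zhang hierarchy \cite{DZ01,LWZ21}.

This theory produces infinite series. The pencils which motivated it, such as those of the KdV, Camassa--Holm and Drinfeld--Sokolov hierarchies, consist of differential operators. So one wants to know \emph{which deformations are Miura equivalent to pencils of differential operators}. We say that these deformations have \emph{finite order}.

The question has accompanied the theory from the start (cf.\ \cite{Lor02,LZ05}). What is known, as far as we are aware, consists of examples \cite{DS85,AF89,Dic95,DLZ08,LZZ15} and of classifications under bounds on the order or on the number of variables \cite{DSKW10,LSV18}. The difficulty is to find an obstruction which holds for operators of every order and survives all Miura transformations.

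Our first main result, Theorem \ref{thm:roots}, provides one. Let $K_z$ have finite order and nonzero central invariants. Evaluate its coefficients on a constant function $u$ and replace $\partial$ by $p$. We prove that the solutions $p=\alpha(u,z)$ of
$$
\det K_z(u;p)=0
$$
which depend on $z$ are flat coordinates of $g_z$, and that they form a crystallographic root system. One pair of roots $\pm\alpha_i$ vanishes at $z=u^i$, and
\begin{equation}\label{eq:length}
g_z(d\alpha_i,d\alpha_i)=-\frac1{12\,c_i(z)}\,.
\end{equation}
No Lie algebra is assumed here. The root system comes from the Jacobi identity alone.

Our second main result, Theorem \ref{thm:main}, is the complete answer for indecomposable semisimple Frobenius manifolds and arbitrary nonzero central invariants. A deformation of finite order exists precisely for the orbit spaces of the Weyl groups $E_6,E_7,E_8,F_4,G_2$, for the spaces of superpotentials
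\begin{equation}\label{eq:models}
\begin{aligned}
A(n,k):\quad &L=y^n+\sum_{j=0}^{n-2}a_jy^j+\sum_{j=1}^k\frac{w_j}{y-v_j}\,,\\
B(n,k):\quad &L=y^{2n}+\sum_{j=0}^{n-1}a_jy^{2j}+\sum_{j=1}^k\frac{w_j}{y^2-v_j^2}\,,\\
D(n,k):\quad &L=y^{2n}+\sum_{j=0}^{n-1}a_jy^{2j}+\frac{w_0}{y^2}+\sum_{j=1}^k\frac{w_j}{y^2-v_j^2}\,,
\end{aligned}
\end{equation}
where $n\geq1$, $k\geq0$, $n+k\geq2$, and for the images of these under the inversion symmetry. We also find all admissible central invariants. They are constant, except on four manifolds of dimension at most 3.

In particular, the Dubrovin--Zhang hierarchy of such a manifold has a bi-Hamiltonian structure of finite order only for $A(n,k)$, $D(n,k)$, $E_6,E_7,E_8$ and their inversions. This never happens for the quantum cohomology of $\mb P^n$. For an irreducible Weyl group of rank at least 2, the Drinfeld--Sokolov pencils are the only deformations of finite order with nonzero central invariants. The non-crystallographic Coxeter groups have none.

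We use several earlier ideas. The description of the central invariants by the symbol is from \cite{DLZ08}, and the determinant of the symbol of a Drinfeld--Sokolov pencil is studied in \cite{LPR19}. Our Lie algebra is the usual isotropy algebra of a Poisson structure at a point. For $W$-algebras it corresponds to the vacuum preserving algebra of \cite{BW92}. The counting argument of Section \ref{sec:curves} is in the spirit of \cite{KS19}. The pencils of type $A(n,k)$ belong to the constrained KP hierarchies \cite{Dic95,LZZ15}. The link between the inversion and reciprocal transformations is from \cite{LXZ12} (see also \cite{LZ11}).

For leading terms which do not come from a Frobenius manifold, and for decomposable Frobenius manifolds, we obtain only the necessary conditions of Theorem \ref{thm:roots}. We do not treat vanishing central invariants.

We work over $\mb C$. All statements are local near a generic point, and domains are shrunk without comment.

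\section{Polynomial curves in $\mf h/W$}
\label{sec:curves}

Let $\Delta\subset\mf h^*$ be an irreducible reduced root system of rank $r$, with Weyl group $W$. A \emph{polynomial curve} is a multivalued function $t(z)\in\mf h$, $z\in\mb C$, whose $W$-invariants are polynomials in $z$ and on which no root vanishes identically.

Choose a branch of $t$ near $z=\infty$. It is a Puiseux series, with monodromy $w\in W$. We write $\ord$ for the leading exponent of such a series. The \emph{discriminant} $\prod_{\alpha\in\Delta}\alpha(t(z))$ is a polynomial of degree
$$
d(t)=\sum_{\alpha\in\Delta}\ord\alpha(t)\,.
$$

\subsection{The models}
\label{sec:models}

We call the following families of polynomial curves the \emph{models}. In the first three, $L=A/B$ is the function \eqref{eq:models}, written with monic polynomials $A$ and $B$, whose coefficients we use as parameters.
\begin{enumerate}[(i)]
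\item $A(n,k)$: here $\Delta=A_{n+k-1}$, and $t=(y_a)$ is formed by the zeros of $A-zB$, modulo a common translation.
\item $B(n,k)$: here $\Delta=B_{n+k}$ or $C_{n+k}$, and $t=(y_a)$, where $\pm y_a$ are the zeros of $A-zB$.
\item $D(n,k)$: here $\Delta=D_{n+k+1}$, and $t$ is defined as in (ii).
\item $E_6,E_7,E_8,F_4,G_2$: here $I_j(t)=s_j-z\delta_{jr}$, where $I_1,\dots,I_r$ are basic invariants of increasing degrees and the $s_j$ are parameters.
\end{enumerate}
The numbers of parameters are $n-1+2k$, $n+2k$, $n+1+2k$ and $r$. In each case the discriminant of a generic member has that many zeros, and they are simple. In (i)--(iii) they are the critical values of $L$, viewed in (iii) as a function of $y^2$.

In (i)--(iii), let $h$ be the order of the pole of $L$ at $\infty$, and let $\tau$ be the coefficient of $y^{h-2}$ in the expansion of $L$ there. In (iv), let $h$ be the Coxeter number and $\tau=s_1$. On a generic member every root has order $1/h$ or $0$. The order $0$ occurs exactly when $k\geq2$ in (i), and when $k\geq1$ in (ii) and (iii).

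\subsection{A characterization of the models}

\begin{proposition}\label{prop:curves}
Let $t$ be a polynomial curve such that $\ord\alpha(t)\geq0$ for all $\alpha\in\Delta$, and
\begin{equation}\label{eq:bound}
0<d(t)\leq r+\dim\mf h^w\,.
\end{equation}
Then $t$ is a constant multiple of a member of a model with $d(t)$ parameters, up to automorphisms of $\Delta$ and the identifications $A_3=D_3$, $B_2=C_2$.
\end{proposition}

\begin{proof}
Write $t=\Lambda z^m+\cdots$ with $\Lambda\neq0$. Then $m>0$. Let $q$ be the denominator of $m$, so that $\Lambda$ is an eigenvector of $w$ whose eigenvalue has order $q$. In each case below we shall find that \eqref{eq:bound} is an equality, which gives the number of parameters.

\smallskip
\emph{Type $A_{N-1}$.}
If the permutation $w$ has $b$ cycles, the bound is $N+b-2$. For cycles $O,O'$, let $I(O,O')$ be the sum of $\ord(y_a-y_{a'})$ over $a\in O$, $a'\in O'$, $a\neq a'$. It is the order of a single-valued series, hence a nonnegative integer.

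Suppose $w\neq1$, and let $O$ be a longest cycle, of length $n$. A difference of two branches in $O$ contains no integral power of $z$, so its order is at least $1/n$. Hence $I(O,O)\geq n-1$, and the analogous bound holds for every cycle. By the ultrametric inequality, for $a'\notin O$ at most one $a\in O$ has $\ord(y_a-y_{a'})<1/n$. Thus
$$
I(O,O')\geq|O'|\,(n-1)/n>0\qquad(O'\neq O)\,.
$$
Adding up, $d(t)\geq(N-b)+2(b-1)$. So equality holds, $I(O,O')=1$ for all $O'\neq O$, and $I(O',O'')=0$ for distinct $O',O''\neq O$.

If there is a second nontrivial cycle $O'$, these conditions force $b=2$ and $n=|O'|=2$. Then $\Lambda$ is proportional to $(1,-1,1,-1)$, up to a permutation. This is the first basis vector for $D_3$, and it falls under the case $\mu=1$ below. Otherwise $\ord(y_a-y_{a'})$ is $1/n$ if $a$ or $a'$ lies in $O$, and $0$ if not.

The last statement also holds for $w=1$, with $n=1$ and a suitable one-point set $O$. Indeed, the pairs whose difference has positive order form a complete multipartite graph with at least one edge. It has at least $N-1$ edges, with equality only for a star.

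After subtracting a common polynomial from the $y_a$, we may therefore assume that $\ord y_a=1/n$ for $a\in O$ and that the other $y_a$ are bounded. Then $\prod_a(y-y_a)=A(y)-zB(y)$ with $\deg B=N-n$. Rescaling and translating $y$ gives $A(n,N-n)$.

\smallskip
\emph{Types $B_N,C_N$ ($N\geq2$) and $D_N$ ($N\geq4$).}
Put $\delta=1$ for $B_N,C_N$ and $\delta=0$ for $D_N$. Call an index $a$ \emph{high} if $\ord y_a=m$, and \emph{low} otherwise. Let $s$ be the number of high indices.

The leading coefficients of the $2s$ high branches $\pm y_a$ split into orbits of the group of roots of unity of order $\mathrm{lcm}(2,q)$. Let $\mu$ be the number of these orbits, counted with multiplicity. Each value then occurs at most $\mu$ times. Counting the roots of order $m$, we get
\begin{equation}\label{eq:count}
d(t)\geq ms\big(4(N-s)+2s-1-\mu+2\delta\big)+d'\,,
\end{equation}
where $d'$ is the contribution of the roots involving only low indices.

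The number $\dim\mf h^w$ counts the positive cycles of the signed permutation $w$. A positive cycle of high indices has length divisible by $q$, so there are at most $s/q$ of them. Let $k\leq N-s$ be the number of positive cycles of low indices.

Suppose first that $\mu=1$ and $q$ is even. Then $q=2s$, and the high indices form one negative cycle. Since $ms\geq\frac12$, the inequalities \eqref{eq:bound} and \eqref{eq:count} give
$$
(N-s-k)+d'\leq1-\delta\,.
$$
If $\delta=1$, it follows that $m=1/(2s)$ and that all low branches have order $0$. Then $\prod_a(y^2-y_a^2)$ is linear in $z$, and we obtain $B(s,N-s)$.

If $\delta=0$, then $w$ has an even number of negative cycles, so $N-s-k\geq1$. Hence $m=1/(2s)$, one low branch changes sign under $w$, and the other low branches are fixed. The branch which changes sign has order at most $-\frac12$, and the other low branches have order $0$. Again $\prod_a(y^2-y_a^2)$ is linear in $z$, and its value at $y=0$ does not depend on $z$. We obtain $D(s,N-s-1)$. This argument also applies to $D_3$.

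In all other cases $s/q\geq1$. Using $m\geq1/q$ and dividing by $s/q$, we get from \eqref{eq:bound} and \eqref{eq:count}
\begin{align*}
2(N-s)+(\mu-1)(q-1)+2\delta&\leq3 &&(q\text{ even},\ 2s=\mu q,\ \mu\geq2)\,,\\
2(N-s)+(\mu-1)(2q-1)+q+2\delta&\leq3 &&(q\text{ odd},\ s=\mu q)\,.
\end{align*}
In the given range of $N$, the only solutions have $s=N$. They are $(\mu,q)=(2,2)$ for $B_2=C_2$, and $(\mu,q)=(2,4),(4,2)$ for $D_4$. For these the inequality is an equality, so every leading coefficient occurs exactly $\mu$ times. Up to signs, permutations and a scalar, $\Lambda$ is $(1,1)$, $(1,1,\sqrt{-1},\sqrt{-1})$ or $(1,1,1,1)$. The identification $B_2=C_2$, or triality, takes it to a vector with a zero coordinate. Then $s<N$, and we are in the first case.

\smallskip
\emph{Exceptional types.}
The number $q$ divides a degree of $W$, since some basic invariant is nonzero at $\Lambda$. The roots vanishing on $\Lambda$ form a parabolic subsystem $\Delta_\Lambda$. Its annihilator is a rational $w$-stable subspace containing $\Lambda$, so it has dimension at least $\varphi(q)$. This gives the following lower bounds for $|\Delta\setminus\Delta_\Lambda|$:
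$$
\begin{array}{c|ccccc}
\varphi(q)&G_2&F_4&E_6&E_7&E_8\\ \hline
1&10&30&32&54&114\\
2&12&40&48&86&168\\
4&&48&66&114&216\\
6&&&72&124&234\\
8&&&&&240
\end{array}
$$
We have $d(t)\geq|\Delta\setminus\Delta_\Lambda|/q$. The right side of \eqref{eq:bound} is at most $2r$, and at most $2r-\varphi(q)$ if $q>1$. Comparing with the table leaves only $q=h$, together with $q=12$ for $E_7$ and $q=6$ for $E_6$.

The element $w$ lies in a parabolic subgroup of rank $r-\dim\mf h^w$, and $q$ divides a degree of this subgroup. For $E_7$ and $q=12$ the rank is therefore at least 6. So $114/12\leq d(t)\leq8$, which is absurd.

For $E_6$ and $q=6$ the rank is at least 4, and $48/6\leq d(t)\leq8$ forces equality everywhere. Thus $w$ is a Coxeter element of a subgroup of type $D_4$, the system $\Delta_\Lambda$ has type $D_4$, and all its roots have order $0$. On the span of $\Delta_\Lambda$ the eigenvalues of $w$ are $1,1,-1,-1$. But $w$ fixes the constant term of $t$, on which no root of $\Delta_\Lambda$ vanishes. So $w$ acts on $\Delta_\Lambda$ as a diagram automorphism, and none has these eigenvalues.

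Hence $q=h$. Then $\Lambda$ is regular and $w$ is a Coxeter element \cite{Spr74}. Now \eqref{eq:bound} reads $rhm\leq r$, so $m=1/h$. The basic invariants of degree less than $h$ are therefore constant on $t(z)$, and the last one has degree 1 in $z$. After rescaling we obtain (iv).
\end{proof}

\section{Semisimple pencils and their deformations}
\label{sec:recall}

\subsection{Deformations and central invariants}

Let $U\subset\mb C^\ell$ be a domain, and let
$$
\mc V=\bigcup_{N}\mc O(U)[[u',\dots,u^{(N)}]]\,.
$$
This is an algebra of differential functions in the sense of \cite{DSK12}. We denote by $\widehat{\mc V}$ its completion with respect to the degree. For $Y\in\mc V^\ell$, let $X_Y$ be the evolutionary vector field with characteristic $Y$, and let $D_Y$ be the Frechet derivative.

A \emph{semisimple pencil} is a Hamiltonian pencil $K_z^{[1]}$, homogeneous of degree 1, for which the determinant of the coefficient $g_z$ of $\partial$ has $\ell$ distinct nonconstant zeros in $z$. These zeros are local coordinates $u^i$, in which $g_z$ has the form \eqref{eq:metric} \cite{DLZ06}. For $z\neq u^i$ the contravariant metric $g_z$ is flat.

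We call a function $\phi(u)$ \emph{flat} if $d\phi$ is parallel, that is, if $K_z^{[1]}d\phi=0$. We write $(\phi,\psi)_z=g_z(d\phi,d\psi)$. For flat functions this does not depend on $u$. If $\phi$ is $\sqrt{z-u^i}$ times a holomorphic function of $(u,z)$, then \eqref{eq:metric} gives
\begin{equation}\label{eq:residue}
(\phi,\phi)_z\big|_{z=u^i}=-\tfrac14\,f^i\,\partial_z(\phi^2)\big|_{z=u^i}\,.
\end{equation}

A \emph{deformation} is a formal Hamiltonian pencil \eqref{eq:pencil}. Its \emph{symbol} $K_z(u;p)$ is obtained by setting $u'=u''=\dots=0$ and $\partial=p$. Skewadjointness gives $K_z(u;-p)^T=-K_z(u;p)$. Hence
\begin{equation}\label{eq:F}
\det K_z(u;p)=p^\ell F(u,z,p)\,,\qquad F(u,z,0)=\prod_if^i\,(u^i-z)\,,
\end{equation}
where $F$ is even in $p$ and has degree $\ell$ in $z$. The zeros of $F$ in $z$ have the expansions
\begin{equation}\label{eq:central}
z=u^i+3c_if^ip^2+O(p^4)\,,
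\end{equation}
and the functions $c_i=c_i(u^i)$ are the central invariants \cite{DLZ08}.

Two deformations with the same leading term are Miura equivalent if and only if their central invariants agree \cite{LZ05,DLZ06}. All choices of the $c_i$ occur \cite{CPS18}. Thus a deformation has finite order if and only if some Hamiltonian pencil of \emph{differential} operators over $\mc V$ has the same leading term and the same central invariants. We say that the central invariants are \emph{nonzero} if none of them vanishes identically.

We shall use the Hamiltonian property in the following form. Let $\zeta$ be a vector of new differential indeterminates, independent of $u$, and let $Y=K_z\zeta$. This is the Hamiltonian vector field of $\tint\zeta\cdot u$, so it preserves $K_z$:
\begin{equation}\label{eq:invariance}
X_Y(K_z)=D_Y\circ K_z+K_z\circ D_Y^*\,.
\end{equation}

\subsection{Frobenius manifolds}
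\label{sec:frob}

The following facts are from \cite{Dub96,Dub99}. Put $\partial_i=\partial/\partial u^i$, $e=\sum_i\partial_i$ and $E=\sum_iu^i\partial_i$. A semisimple pencil comes from a Frobenius manifold if the metric $\eta=\sum_i(du^i)^2/f^i$ is invariant under $e$, homogeneous under $E$, and \emph{potential}. The last condition means that $1/f^i=\partial_i\tau$ for some function $\tau$.

In this case the flat functions can be chosen to satisfy $\partial_z\phi=-e(\phi)$. The vector $\psi_i=\sqrt{f^i}\,\partial_i\phi$ then solves the Fuchsian system
\begin{equation}\label{eq:GM}
(\mc U-z)\,\partial_z\psi=\big(\tfrac12+V\big)\psi\,,\qquad
\mc U=\mathrm{diag}(u^1,\dots,u^\ell)\,,\quad V^T=-V\,.
\end{equation}
The form $(\cdot\,,\cdot)_z$ is constant and nondegenerate on its $\ell$-dimensional space of solutions.

Up to sign, there is a unique flat function $\pi_i$ which is $\sqrt{z-u^i}$ times a holomorphic function and satisfies $(\pi_i,\pi_i)_z=1$. It spans the flat functions which change sign around $z=u^i$. The monodromy around $u^i$ is the reflection in $\pi_i$, and the solutions orthogonal to $\pi_i$ are holomorphic at $u^i$.

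Continue $\pi_1,\dots,\pi_\ell$ to a base point along disjoint paths. For the standard choice of paths their Gram matrix is $\frac12(S+S^T)$, where $S$ is the Stokes matrix. We call the Frobenius manifold \emph{indecomposable} if the $\pi_i$ do not split into two mutually orthogonal sets.

If $\tau$ is homogeneous of nonzero degree and $e(\tau)=0$, then $\tau^{-2}\eta$ defines another Frobenius manifold with the same canonical coordinates. It is called the \emph{inversion} of the first.

\section{The root system of a pencil of finite order}
\label{sec:roots}

Throughout this section $K_z$ is a deformation consisting of differential operators over $\mc V$. Then $F$ is a polynomial in $z$ and $p$. Near a generic point $(u,z)$, its zeros $p=\alpha(u,z)$ are holomorphic functions. Let $\Delta$ be the set of those which are not constant in $z$.

\begin{theorem}\label{thm:roots}
Assume that the central invariants are nonzero. Then:
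\begin{enumerate}[(a)]
\item The elements of $\Delta$ are flat functions. The form $(\cdot\,,\cdot)_z$ is nondegenerate on their span, and $\Delta$ is a reduced crystallographic root system.
\item Exactly one pair of roots $\pm\alpha_i$ tends to $0$ as $z\to u^i$. Every root is obtained from some $\alpha_i$ by analytic continuation in $z$. Formula \eqref{eq:length} holds, and the $c_i$ are algebraic functions.
\item No root tends to $0$ as $z$ tends to a point of $\mb P^1$ other than $u^1,\dots,u^\ell$.
\end{enumerate}
\end{theorem}

The proof rests on three lemmas. In them $z$ is fixed and different from all $u^i$. We drop it from the notation, and we write $K'$ for the derivative of the symbol with respect to $p$.

If $\alpha\neq0$ is a simple zero of $\det K(u;p)$, then the kernel of $K(u;\alpha)$ is spanned by one vector $v_\alpha$. The vector $v_{-\alpha}$ spans the left kernel, and
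$$
\kappa_\alpha:=v_{-\alpha}\cdot K'(u;\alpha)v_\alpha\neq0\,.
$$
Differentiating $K(u;\alpha)v_\alpha=0$ with respect to $u$, we find
\begin{equation}\label{eq:perturb}
v_{-\alpha}\cdot(\partial_iK)(u;\alpha)\,v_\alpha=-\kappa_\alpha\,\partial_i\alpha\,.
\end{equation}

\begin{lemma}\label{lem:flat}
A simple nonzero zero $\alpha(u)$ of $\det K(u;p)$ is a flat function.
\end{lemma}

\begin{proof}
Normalize $v_\alpha$ by $\nu\cdot v_\alpha=1$ for a constant vector $\nu$. Since $\kappa_\alpha\neq0$, the map
\begin{equation}\label{eq:bijection}
(\chi,b)\mapsto K(u;\alpha)\chi+b\,K'(u;\alpha)v_\alpha\,,\qquad\nu\cdot\chi=0\,,
\end{equation}
is bijective. By induction on the degree, there are therefore $a=\alpha+\cdots\in\widehat{\mc V}$ and $v=v_\alpha+\cdots\in\widehat{\mc V}^\ell$ such that
\begin{equation}\label{eq:WKB}
K(\partial+a)\,v=0\,,\qquad\nu\cdot v=1\,.
\end{equation}
Here $K(\partial+a)$ is obtained from $K$ by substituting $\partial+a$ for $\partial$.

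Let $\dot K[b]$ be the derivative of $K(\partial+a)$ with respect to $a$ in the direction $b$. Conjugating $K(\partial+a)$ by a function shows that
$$
K(\partial+a)\circ\gamma-\gamma K(\partial+a)=\dot K[\partial\gamma]\,.
$$
Let $Y=K\zeta$ be as in \eqref{eq:invariance}, with $\deg\zeta^{(n)}=n$. Write
$$
X_Y(v)+D_Y^*(\partial+a)\,v=\gamma v+\chi\,,\qquad\nu\cdot\chi=0\,.
$$
Applying $X_Y$ to \eqref{eq:WKB} and using \eqref{eq:invariance}, we get
$$
K(\partial+a)\chi+\dot K\big[X_Y(a)+\partial\gamma\big]v=0\,.
$$
The terms of lowest degree in this equation are given by the injective map \eqref{eq:bijection}. Hence $X_Y(a)=-\partial\gamma$. In degree 1 this says that $d\alpha\cdot K^{[1]}\zeta$ is a total derivative. Integrating by parts, we obtain $K^{[1]}d\alpha=0$.
\end{proof}

For two vectors of indeterminates $\xi,\zeta$, consider the skewsymmetric bidifferential operator
$$
C(\xi,\zeta)=D_{K\xi}^*\,\zeta=\frac{\delta}{\delta u}\int\zeta\cdot K\xi\,.
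$$
Equation \eqref{eq:invariance} can be rewritten as
\begin{equation}\label{eq:algebroid}
K\,C(\xi,\zeta)=X_{K\xi}(K)\zeta-X_{K\zeta}(K)\xi=[K\xi,K\zeta]\,.
\end{equation}
Now evaluate all coefficients at a constant function $u$. Let $\mf g$ be the space of solutions $\xi(x)$ of the constant coefficient system $K(u;\partial_x)\xi=0$. It is finite dimensional, and $\mf g=\bigoplus_p\mf g_p$, where $\mf g_p$ consists of the solutions of the form $(\text{polynomial})\,e^{px}$. The space $\mf g_0$ contains all constant covectors. For a simple zero $\alpha$, the space $\mf g_\alpha$ is spanned by $e_\alpha=v_\alpha e^{\alpha x}$.

\begin{lemma}\label{lem:lie}
The operation $C$ makes $\mf g$ a Lie algebra, and $[\mf g_p,\mf g_{p'}]\subset\mf g_{p+p'}$.
\end{lemma}

\begin{proof}
By \eqref{eq:algebroid}, $\mf g$ is closed under $C$. The grading is respected because $C$ has constant coefficients at $u$. For three vectors of indeterminates $\xi,\zeta,\theta$, equations \eqref{eq:invariance} and \eqref{eq:algebroid} give
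$$
[K\theta,[K\xi,K\zeta]]=K\big(X_{K\theta}(C)(\xi,\zeta)+C(\theta,C(\xi,\zeta))\big)\,.
$$
The cyclic sum of the left side is zero. The operator $K$ is injective on expressions linear in $\xi$, as one sees by taking the lowest degree and then the highest derivative of $\xi$. So the cyclic sum of the expression in parentheses vanishes. On $\mf g$ its first term is zero, and what remains is the Jacobi identity.
\end{proof}

\begin{lemma}\label{lem:brackets}
For a simple nonzero zero $\alpha$ and a constant covector $\xi$, we have
$$
[\xi,e_\alpha]=-g(\xi,d\alpha)\,e_\alpha\,,\qquad[e_\alpha,e_{-\alpha}]=-\kappa_\alpha\,d\alpha\,.
$$
\end{lemma}

\begin{proof}
We compute $C(e_\alpha,e_{-\alpha})$ first. The exponentials cancel, so only the derivative with respect to the undifferentiated $u$ contributes. The second formula is thus \eqref{eq:perturb}.

For the first, write $C(\xi e^{sx},e_\alpha)=R(s)e^{(\alpha+s)x}$. We have $R(0)=\lambda v_\alpha$ for some scalar $\lambda$. Since $K(u;s)\xi=s\,g\xi+O(s^2)$, equation \eqref{eq:algebroid} gives
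$$
K(u;\alpha+s)R(s)=s\sum_i(g\xi)^i\,(\partial_iK)(u;\alpha)\,v_\alpha+O(s^2)\,.
$$
Differentiate at $s=0$ and multiply by $v_{-\alpha}$. By \eqref{eq:perturb} we get $\lambda\kappa_\alpha=-\kappa_\alpha\,g(\xi,d\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}]
Fix a generic $u$. By \eqref{eq:F}, the degree of $F$ in $z$ does not drop at $p=0$, and the zeros of $F(u,z,0)$ are the $u^i$. This proves (c).

It also shows that every irreducible factor of $F$ which involves $z$ vanishes at some point $(z,p)=(u^i,0)$. Since $u^i$ is a simple zero of $F(u,z,0)$, this factor has multiplicity one. So the elements of $\Delta$ are simple zeros of $F$ for generic $z$, and they are flat by Lemma \ref{lem:flat}.

By \eqref{eq:central}, exactly two zeros $\pm\alpha_i$ tend to $0$ as $z\to u^i$. They are $\sqrt{z-u^i}$ times holomorphic functions, with
$$
\alpha_i^2=\frac{z-u^i}{3c_if^i}+O\big((z-u^i)^2\big)\,.
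$$
By irreducibility, every element of $\Delta$ is a continuation of some $\alpha_i$. The function $(\alpha_i,\alpha_i)_z$ is algebraic in $z$ and independent of $u$. By \eqref{eq:residue}, its value at $z=u^i$ is $-1/(12c_i)$. This proves (b). It also shows that $(\alpha,\alpha)_z\neq0$ for all $\alpha\in\Delta$ and generic $z$.

Let $\alpha,\beta\in\Delta$. By Lemma \ref{lem:brackets}, suitable multiples of $e_\alpha$ and $e_{-\alpha}$ form an $sl_2$-triple in $\mf g$ with $-2\,d\alpha/(\alpha,\alpha)_z$. The last element acts on $e_\beta$ by the scalar
$$
j=2(\alpha,\beta)_z/(\alpha,\alpha)_z\,.
$$
Since $\mf g$ is finite dimensional, $j$ is an integer and $\mf g_{\beta-j\alpha}\neq0$. So the flat function $\gamma=\beta-j\alpha$ is a zero of $\det K_z(u;p)$.

We claim that $\gamma\in\Delta$. Otherwise $\gamma$ is independent of $z$, and hence flat for all $z$. Then $(\gamma,\alpha_i)_z$ is independent of $u$ and changes sign around $u^i=z$, so it is zero. By continuation, $\gamma$ is orthogonal to $\Delta$. This contradicts $(\gamma,\gamma)_z=(\beta,\beta)_z\neq0$.

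Thus $\Delta$ is stable under its reflections and has integral Cartan numbers. These reflections generate a finite group of transformations of the span of $\Delta$. Averaging over this group kills every root, so the span contains no nonzero invariant vector. In particular, the form is nondegenerate on it, and $\Delta$ is a root system. It is reduced because only two roots vanish at $z=u^i$.
\end{proof}

\section{Pencils of finite order attached to the models}
\label{sec:existence}

In this section we prove the following

\begin{proposition}\label{prop:exist}
Consider a model of Section \ref{sec:models}, and let $u^1,\dots,u^\ell$ be the zeros of its discriminant.
\begin{enumerate}[(a)]
\item The metric $\eta=\sum_i\partial_i\tau\,(du^i)^2$ defines an indecomposable Frobenius manifold. The functions $\alpha(t)$, $\alpha\in\Delta$, are flat, and their scalar products are those of $\Delta$, up to a constant factor.
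\item Let $c(z)\neq0$ be a polynomial with $\deg c\leq2\min_\alpha\ord\alpha(t)$. Then there is a deformation by differential operators whose root system consists of the functions $c(z)^{-1/2}\alpha(t)$.
\item If $h\neq2$, the same holds for the inversion, with $\alpha(t)/\tau$ in place of $\alpha(t)$.
\end{enumerate}
\end{proposition}

By Section \ref{sec:models}, the bound in (b) allows nonconstant $c$ in only three cases: $\deg c\leq1$ for $A(2,0)$ and $A(2,1)$, and $\deg c\leq2$ for $A(1,1)$.

\subsection{Classical $W$-algebras}

We recall some facts on the principal classical $W$-algebra $\mc W(\mf a)$ of a reductive Lie algebra $\mf a$ \cite{DS85,DLZ08}. It is an algebra of differential polynomials. A constant value of its generators is the set of basic invariants of an element $t$ of the Cartan subalgebra. The Miura map shows that its Hamiltonian operator has no term of degree $0$, and that its leading term is the constant metric in the coordinates $t$. It also shows that $\frac12\tint(t,t)$ generates translations.

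The determinant of the symbol is
\begin{equation}\label{eq:Wdet}
\mathrm{const}\cdot p^{\rk\mf a}\prod_\alpha\big(p-\alpha(t)\big)\,,
\end{equation}
where $\alpha$ runs over the roots of $\mf a$ (cf.\ \cite{LPR19}). Indeed, the horizontal sections of the adjoint connection of a constant oper give elements of the kernel of the Hamiltonian operator. So all $\alpha(t)$ are zeros, and the determinant is weighted homogeneous of degree $\dim\mf a$.

For the classical Lie algebras, the generators are the coefficients of a monic scalar Lax operator $A$. For $gl_N$, $sp_{2N}$ and $so_{2N+1}$ it is a differential operator of order $N$, $2N$ and $2N+1$, which is arbitrary, selfadjoint and skewadjoint respectively. For $so_{2N}$ it is a skewadjoint differential operator of order $2N-1$ plus a term $\rho\,\partial^{-1}\circ\rho$.

The brackets between the coefficients of $A$ are given by an Adler type formula, which we abbreviate as $\{A,A\}=\Ad(A)$. The expression $\Ad(A)$ is quadratic in $A$. With the trace form as normalization, it is the same for all $N$ within each of the series $gl$, $sp$, $so$ \cite{DSKV18}.

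\subsection{Change of the independent variable}

\begin{lemma}\label{lem:recip}
Let $K_z$ be a deformation by differential operators, and let $\tau(u)$ be a nowhere vanishing function. Suppose that $K_z\,d\tau=m\,u'$ and $(\tau,\tau)_z=2m\tau$ for a constant $m$. Then, in the independent variable $\hat x$ given by $d\hat x=\tau\,dx$, the Poisson brackets of local functionals are again given by a pencil of differential operators. Its symbol is $\tau K_z(u;\tau p)$.
\end{lemma}

\begin{proof}
We can write
$$
K_z\circ d\tau=mu'+S\circ\partial\,,\qquad
d\tau\cdot K_z\circ d\tau=m(\tau\partial+\partial\circ\tau)+\partial\circ T\circ\partial\,,
$$
with differential operators $S$ and $T$. For the second equation, note that a skewadjoint operator which kills $1$ has the form $a\partial+\partial\circ T\circ\partial$ with constant $a$. Here $a=0$, since $(\tau,\tau)_z=2m\tau$.

A variation $\delta u$ at fixed $x$ is the variation $\delta u-(u'/\tau)\,\partial^{-1}\delta\tau$ at fixed $\hat x$. So a local functional with variational derivative $\xi$ in the variable $\hat x$ has, in the variable $x$, the variational derivative $\tau\xi+\theta\,d\tau$. Here $\theta\in\mc V$ satisfies $\theta'=u'\cdot\xi$.

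Take a second functional, with corresponding data $\zeta$ and $\vartheta$. In their bracket, the terms containing undifferentiated $\theta$ or $\vartheta$ cancel after integration by parts. What remains is
$$
\int\big(\tau\zeta\cdot K_z(\tau\xi)+\tau\zeta\cdot S\theta'-\tau\xi\cdot S\vartheta'-\vartheta'\,T\theta'\big)\,dx\,.
$$
This is a bidifferential expression in $\xi$ and $\zeta$, linear in $z$. It satisfies the Jacobi identity, being the same bracket as before. Its last three terms contain $u'$, so they do not contribute to the symbol.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exist}}

We start with constant $c$. Rescaling $x$, we may take $c=1$.

For the exceptional models we use the Drinfeld--Sokolov pencil. It is obtained from $\mc W(\mf a)$ by shifting the top generator by $-z$.

For the other models we take two Lax operators $A$ and $B$, belonging to the following pairs of Lie algebras:
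$$
\begin{array}{ll}
A(n,k):&(gl_{n+k},\,gl_k)\,,\\
B(n,k):&(so_{2n+2k+1},\,so_{2k+1})\ \text{ or }\ (sp_{2n+2k},\,sp_{2k})\,,\\
D(n,k):&(so_{2n+2k+2},\,so_{2k+1})\,.
\end{array}
$$
In each case $A-zB$ is a Lax operator of the same type as $A$, and the ratio of the symbols of $A$ and $B$ is $L$ (for $gl$, up to a translation of $y$). Define a Poisson bracket, depending on $z$, by
\begin{gather*}
\{A-zB,A-zB\}=\Ad(A-zB)\,,\\
\{B,B\}=-\Ad(B)\,,\qquad\{A-zB,B\}=0\,.
\end{gather*}
This is a tensor product of two $W$-algebras, the second with the opposite bracket. We have
$$
\{A,B\}=-z\Ad(B)\,,\qquad\{A,A\}=\Ad(A-zB)-z^2\Ad(B)\,.
$$
Both expressions are linear in $z$, because $\Ad$ is quadratic. In type $D$ the brackets of $\rho$ are determined by those of the coefficient $\rho^2$, so they are linear in $z$ as well. We have obtained a Hamiltonian pencil.

In type $A$ one variable must be removed. Let $\theta$ be the difference of the subleading coefficients of $A$ and $B$. For every $z$ it generates the simultaneous conjugation of $A$ and $B$ by functions, and it is a free boson whose bracket does not depend on $z$. Conjugating $A$ and $B$ so that $\theta=0$ gives free generators of its centralizer. The whole algebra is the tensor product of this centralizer and the free boson. We keep only the centralizer.

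Now apply \eqref{eq:Wdet} to both factors. The function $F$ in \eqref{eq:F} is the product of $\prod_{\alpha\in\Delta}(p-\alpha(t))$ and a factor independent of $z$. Setting $p=0$, we see that the leading term is semisimple, with canonical coordinates $u^1,\dots,u^\ell$.

The flat coordinates of $g_z$ are the zeros $y_a$ and the poles $v_j$ of $L-z$, taken modulo a common translation in type $A$. The metric is proportional to $\sum dy_a^2-\sum dv_j^2$, restricted in type $A$ to the subspace on which $\sum y_a-\sum v_j$ is constant. These coordinates are invariant under $e+\partial_z$ and homogeneous of degree $m=1/h$ in $(u,z)$. Hence $E-ze$ is $m$ times the radial vector field, and so it is the gradient of a multiple of the corresponding quadratic form.

Expanding $\log(L-z)$ at $y=\infty$ shows that this quadratic form is a multiple of $\tau$ plus a function of $z$. The same statements are clear for the exceptional models. After rescaling the pencil, we thus have
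\begin{equation}\label{eq:tau}
\begin{gathered}
g_z(d\tau,\cdot\,)=E-ze\,,\qquad(E-ze)\,\alpha(t)=m\,\alpha(t)\,,\\
(\tau,\tau)_z=2m\tau-z\,e(\tau)\,.
\end{gathered}
\end{equation}
Here $e(\tau)$ is a constant, which is nonzero exactly when $h=2$. The first equation says that $f^i\partial_i\tau=1$. The monodromy group of $t$ is the irreducible group $W$, so the Frobenius manifold is indecomposable. This proves (a), and (b) for constant $c$. Since the quadratic form generates translations, we also have $K_z\,d\tau=m\,u'$.

It remains to treat the three models with nonconstant $c$. For $A(2,0)$, take the Virasoro operator
$$
J=Q\partial+\tfrac12Q'-c(z)\partial^3\,,\qquad Q=u-z\,.
$$

For $A(1,1)$, take variables $a,b$ and put $Q=b+z(a+\sigma a')+z^2$, where $\sigma^2$ is the coefficient of $z^2$ in $c$. Let $Q$ have the bracket $J$, let $a$ have the bracket $-\partial$, and let the two commute. The coefficient of $z^2$ in the bracket of $b$ with itself is
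$$
(\partial-\sigma^2\partial^3)-(1+\sigma\partial)\,\partial\,(1-\sigma\partial)=0\,,
$$
so we get a pencil (cf.\ \cite{AF89}). Its roots satisfy $\alpha^2=(z^2+az+b)/c(z)$. Translations are generated by $\tint(2b-\frac12a^2)$, which is a multiple of $\tint\tau$.

For $A(2,1)$, use $\mc W(sl_3)$ with its Virasoro generator $T$, its primary generator $\Phi$, and a central parameter $c$. The bracket $\{T,T\}$ is linear in $(c,T)$, the bracket $\{T,\Phi\}$ is linear in $\Phi$, and $\{\Phi,\Phi\}$ is homogeneous quadratic in $(c,T)$ \cite{DSKW10}. Substitute $c=c(z)$, $T=u-z$ and $\Phi=w+zv$. The coefficient of $z^2$ in $\{\Phi,\Phi\}$ is then a constant coefficient operator $S$ with nonzero term of first order. Let $v$ have the bracket $-S$ and commute with $T$ and $\Phi$. The resulting brackets of $u,v,w$ are linear in $z$. After normalizing the generators, the roots are $c(z)^{-1/2}$ times the differences of the zeros of $y^3+(u-z)y+w+zv$.

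In these three cases, \eqref{eq:residue} shows that the leading term is the one in (a), up to a constant factor. This completes (b). Part (c) follows from \eqref{eq:tau} and Lemma \ref{lem:recip}. \qed

\section{Deformations of finite order of Frobenius manifolds}
\label{sec:main}

\subsection{The classification}

From now on, a \emph{model} also means the Frobenius manifold of Proposition \ref{prop:exist}(a). Its inversion is defined when $h\neq2$.

\begin{theorem}\label{thm:main}
Let $M$ be an indecomposable semisimple Frobenius manifold. A deformation of its pencil with nonzero central invariants $c_1,\dots,c_\ell$ has finite order if and only if the following two conditions hold.
\begin{enumerate}[(a)]
\item Up to rescaling the metric, $M$ is locally isomorphic to one of the models $A(n,k)$, $B(n,k)$, $D(n,k)$, $E_6,E_7,E_8,F_4,G_2$, or to the inversion of one of them.
\item We have $c_i=c(u^i)/|\alpha_i|^2$, where $\alpha_i$ is the root of the model vanishing at $z=u^i$, and $c$ is a nonzero polynomial. The degree of $c$ is at most $1$ for $A(2,0)$ and $A(2,1)$, at most $2$ for $A(1,1)$ and its inversion, and $0$ in all other cases.
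\end{enumerate}
Here a model may be taken with either of its root systems when there are two.
\end{theorem}

\begin{proof}
Sufficiency follows from Proposition \ref{prop:exist}, formula \eqref{eq:length}, and the classification of deformations by their central invariants. We prove necessity in four steps.

\smallskip
\emph{Step 1: the polynomial curve.}
Let $\Delta$ be the root system of Theorem \ref{thm:roots}. The function $\alpha_i$ is flat and changes sign around $z=u^i$. By \eqref{eq:length}, it equals $(-12c_i(z))^{-1/2}\pi_i$.

By Theorem \ref{thm:roots}(b), the roots are therefore proportional to the continuations of the $\pi_i$. So the Weyl group $W$ of $\Delta$ is the monodromy group, acting on the span $\mf h^*$ of the $\pi_i$. It is irreducible, since $M$ is indecomposable.

An irreducible root system is determined by its Weyl group up to a scalar and finitely many choices. Hence
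$$
\Delta=c(z)^{-1/2}\Delta^0\,,
$$
where $\Delta^0\subset\mf h^*$ is a fixed root system and $c$ is algebraic. Both $\Delta$ and $\Delta^0$ are stable under continuation in $z$, so $c$ is rational.

The elements of $\Delta^0$ define an algebraic function $t(u,z)\in\mf h$. By \eqref{eq:GM} and the form of the $\pi_i$, it is finite for all $z\in\mb C$. So it is a polynomial curve for each $u$.

We now apply Theorem \ref{thm:roots}(c). At a finite pole of $c$ all roots in $\Delta$ would tend to $0$, so $c$ is a polynomial. The zeros of $\alpha(t)$, $\alpha\in\Delta^0$, move with $u$, since $t$ is invariant under $e+\partial_z$. For generic $u$ they therefore avoid the zeros of $c$, and so they lie among the $u^i$. By Theorem \ref{thm:roots}(b), each $u^i$ is a simple zero of the discriminant of $t$. Finally, no root in $\Delta$ tends to $0$ at $z=\infty$. Thus
\begin{equation}\label{eq:orders}
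d(t)=\ell\,,\qquad\ord\alpha(t)\geq\tfrac12\deg c\quad(\alpha\in\Delta^0)\,.
\end{equation}

\smallskip
\emph{Step 2: the inequality $\ell\leq r+\dim\mf h^w$.}
The space of solutions of \eqref{eq:GM} is an orthogonal sum $\mf h^*\oplus\mc P$, where $\dim\mc P=\ell-r$. The elements of $\mc P$ are holomorphic at every $u^i$ and have moderate growth, so they are polynomials in $z$. In particular, the monodromy at $\infty$ has finite order.

Let $\mc L$ be the space of solutions which are Laurent series in $1/z$. Its dimension is $\dim\mf h^w+\dim\mc P$. Since the monodromy at $\infty$ is semisimple, $\dim\mc L$ is also the number of eigenvalues of $V$ in $\frac12+\mb Z$, counted with multiplicity.

If a solution in $\mc L$ has leading term $z^j\psi_0$, then $V\psi_0=-(j+\frac12)\psi_0$. Comparing dimensions, we see that all these eigenvalues are accounted for by leading terms, with their full multiplicities. The spectrum of $V$ is symmetric under change of sign. So the solutions in $\mc L$ which are $O(1/z)$ form a subspace of dimension $\frac12\dim\mc L$.

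This subspace contains no nonzero polynomial. Hence $\dim\mc P\leq\frac12\dim\mc L$, that is, $\ell-r\leq\dim\mf h^w$.

\smallskip
\emph{Step 3: comparison with a model.}
By Step 2 and \eqref{eq:orders}, Proposition \ref{prop:curves} applies. On an open set where the orders of the roots are constant, it gives
$$
t(u,z)=\lambda(u)\,t^0(\sigma(u),z)\,,
$$
where $\lambda$ is holomorphic and nonzero, and $\sigma$ is a holomorphic map to the parameter space of an $\ell$-dimensional model $t^0$. The zeros of the discriminant at $\sigma(u)$ are the coordinates $u^i$. Hence $\sigma$ is a local isomorphism which preserves canonical coordinates, and we use it as an identification.

Condition (b) now follows from \eqref{eq:length} and \eqref{eq:orders}.

\smallskip
\emph{Step 4: the metric.}
Let $\eta^0$ and $g^0_z$ be the metrics of the model. The functions $\alpha(t)$ for $M$ and $\alpha(t^0)$ for the model have constant squared lengths. After rescaling the metric of $M$, these lengths agree. Then \eqref{eq:residue} gives $\eta=\lambda^2\eta^0$.

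Both metrics are potential, and $\eta^0=\sum_i\partial_i\tau\,(du^i)^2$. Hence $d\lambda\wedge d\tau=0$, so $\lambda$ is a function of $\tau$. Put $l=d\log\lambda/d\tau$. Using \eqref{eq:tau} and $g_z=\lambda^{-2}g_z^0$, we compute for $\phi=\alpha(t^0)$
$$
g_z\big(d(\lambda\phi),d(\lambda\phi)\big)-g^0_z(d\phi,d\phi)
=\phi^2\,l\,\Big(2m+l\big(2m\tau-z\,e(\tau)\big)\Big)\,.
$$
The left side is zero for all $z$. So either $l=0$, or $e(\tau)=0$ and $l=-1/\tau$. In the first case $M$ is the model, and in the second it is its inversion.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:DZ}
The bi-Hamiltonian structure of the Dubrovin--Zhang hierarchy of an indecomposable semisimple Frobenius manifold has finite order if and only if, up to rescaling the metric, the manifold is locally isomorphic to $A(n,k)$, $D(n,k)$, $E_6$, $E_7$, $E_8$, or to the inversion of one of them.
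\end{corollary}

\begin{proof}
All central invariants equal $\frac1{24}$. By Theorem \ref{thm:main}(b), this is admissible exactly when all $\alpha_i$ have the same length. Every root is $W$-conjugate to some $\alpha_i$, so this means that the root system is simply laced.
\end{proof}

\begin{corollary}\label{cor:coxeter}
Let $M$ be the orbit space of an irreducible finite Coxeter group $W$ of rank at least $2$. If $W$ is not crystallographic, then no deformation with nonzero central invariants has finite order. If $W$ is crystallographic, then every such deformation of finite order is Miura equivalent, after rescaling, to the Drinfeld--Sokolov pencil of a simple Lie algebra with Weyl group $W$.
\end{corollary}

\begin{proof}
The monodromy group of $M$ is $W$ \cite{Dub96}. By Step 1 above, it is the Weyl group of a root system $\Delta^0$, which here has rank $\ell\geq2$. This excludes $A(2,0)$, $A(2,1)$ and $A(1,1)$, so $c$ is constant. By \eqref{eq:Wdet} and \eqref{eq:length}, the central invariants are then proportional to those of the Drinfeld--Sokolov pencil of $\Delta^0$.
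\end{proof}

\begin{corollary}\label{cor:Pn}
For $n\geq1$, the pencil of the quantum cohomology of $\mb P^n$ has no deformation of finite order with nonzero central invariants.
\end{corollary}

\begin{proof}
For a suitable choice of paths, the entries of the Stokes matrix above the diagonal are $\pm\binom{n+1}{j-i}$ \cite{Guz99}. So the manifold is indecomposable, and $|(\pi_1,\pi_2)_z|=(n+1)/2$. For $n\geq2$ this exceeds $1$, which is impossible for unit vectors proportional to roots.

For $n=1$, the components of the metric $\eta$ are homogeneous of degree $-1$ in the canonical coordinates. For a model this degree is $2/h-1$, and for its inversion it is $-2/h-1$.
\end{proof}

\begin{remark}
Finite crystallographic monodromy does not suffice for finite order. By Theorem \ref{thm:main}, if the monodromy group has rank $\ell$, then the manifold must be the orbit space of a Weyl group or its inversion. The other indecomposable algebraic Frobenius manifolds with such monodromy are excluded.
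\end{remark}

\begin{remark}
The hierarchy of $\mb P^1$ is the extended Toda hierarchy, whose pencil consists of difference operators. For such pencils the function $F$ is entire in $p$, and the Lie algebra of Lemma \ref{lem:lie} is infinite dimensional. It is natural to expect a version of Theorem \ref{thm:main} for them, with affine root systems in place of finite ones. We have not proved this.
\end{remark}

\end{document}
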